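\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[The Tits alternative for cluster automorphisms]{The Tits alternative for automorphisms of cluster algebras}
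\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tits alternative for the group of cluster automorphisms of a cluster algebra of any rank whose quiver has a non-degenerate Jacobi-finite potential, for instance a quiver with a reddening sequence. We also prove that the degrees of the iterates of such an automorphism are bounded, grow linearly, or grow exponentially at a rate which is an algebraic unit.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Definition of $\calC(Q)$}
Let $Q$ be a quiver with vertices $1,\dots,N$, without loops and oriented $2$-cycles, and let $(b_{ij})$ be its skew-symmetric matrix. The cluster algebra $\calC(Q)$ is the subring of $\bbQ(x_1,\dots,x_N)$ generated by all the elements obtained by iterating the mutations
$$x_kx_k'=\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+},\qquad [b]_+=\max(b,0).$$

A complex potential on $Q$ will be called \emph{admissible} if it is non-degenerate in the sense of \cite{DWZ1} and its Jacobian algebra is finite-dimensional. We say that $Q$ is \emph{Jacobi-finite} if it has an admissible potential. This is the standard hypothesis under which $\calC(Q)$ has a Hom-finite categorification \cite{Amiot}, and it depends only on the mutation class. It holds whenever $Q$ has a reddening sequence (see \cite{KD}). In particular it holds for acyclic quivers, and for the quivers of Grassmannians, positroid varieties and, more generally, simply laced braid varieties \cite{CGGLSS}.

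\subsection{The group $\Gamma(Q)$}
An automorphism of $\calC(Q)$ is a \emph{cluster automorphism} if it sends clusters to clusters and commutes with mutations \cite{ASS}. Those which preserve the orientation of the quivers form a subgroup of finite index, the \emph{cluster modular group} $\Gamma=\Gamma(Q)$ of Fock and Goncharov \cite{FG}.

We use the following model of $\Gamma$. The mutation at $k$ acts on a torus with coordinates $u_1,\dots,u_N$ by
\begin{equation}\label{eq:Y}
u_k'=u_k^{-1},\qquad u_j'=u_j\,u_k^{[b_{kj}]_+}(1+u_k)^{-b_{kj}}\quad (j\ne k).
\end{equation}
A sequence of mutations and relabellings which transforms $Q$ into itself therefore defines a birational transformation of $\bbP^N_\bbQ$. By the synchronicity theorem \cite{Nak}, these transformations form a group isomorphic to $\Gamma$, and each of them is determined by its matrix of $c$-vectors. We write $\deg\varphi$ for the degree of the transformation $\varphi$, and
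$$\lambda(\varphi)=\lim_{n\to\infty}(\deg\varphi^n)^{1/n}$$
for its dynamical degree. Its logarithm is the algebraic entropy of $\varphi$.

Replacing $(+,\times)$ by $(\max,+)$ in \eqref{eq:Y} gives the tropical mutation $\mu_k$ of $V=\bbR^N$:
\begin{equation}\label{eq:trop}
m_k'=-m_k,\qquad m_j'=m_j+[b_{jk}]_+[m_k]_+-[-b_{jk}]_+[-m_k]_+ .
\end{equation}
In this way $\Gamma$ acts on $V$. Each $g\in\Gamma$ is given by a matrix of $\GL_N(\bbZ)$ on each cone of some complete rational fan. If $e_1,\dots,e_N$ is the standard basis, the points $g(-e_j)$ are, up to sign, the rows of the matrix of $c$-vectors. Hence they determine $g$.

\subsection{The results}
In rank $2$, Blanc and Dolgachev \cite{BD} determined all automorphisms of a cluster algebra, and the cluster automorphisms form a dihedral group. In higher rank the groups $\Gamma(Q)$ include, up to finite index, the mapping class groups of marked surfaces \cite{ASS,BS}. They have been computed in several other families, see for instance \cite{ASS,Fraser}, but there is no description for a general quiver. We show that two basic theorems on mapping class groups have analogues for all Jacobi-finite quivers.

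\begin{theorem}\label{Thm:Tits}
Let $Q$ be a Jacobi-finite quiver with $N$ vertices, and let $H$ be any group of cluster automorphisms of $\calC(Q)$. Then either $H$ contains a free group of rank $2$, or $H$ is virtually solvable, of Hirsch length at most $(N+2)N^2$.
\end{theorem}

Thus $\Gamma(Q)$ contains no infinite torsion group, no group of intermediate growth, and no copy of $\bbZ\wr\bbZ$ or of Thompson's group $F$. Its amenable subgroups are exactly its virtually solvable ones.

\begin{theorem}\label{Thm:Growth}
Let $Q$ be a Jacobi-finite quiver with $N$ vertices, and let $\varphi\in\Gamma(Q)$. Then exactly one of the following holds.
\begin{enumerate}
\item The order of $\varphi$ is finite.
\item There is $c>0$ such that $c^{-1}n\le\deg\varphi^n\le cn$ for all $n\ge1$.
\item We have $\lambda=\lambda(\varphi)>1$, and $\varphi(z)=\lambda z$ for some non-zero $z\in V$. The number $\lambda$ is an algebraic unit of degree at most $N$, and all its conjugates $\lambda'$ satisfy $\lambda^{-1}\le|\lambda'|\le\lambda$.
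\end{enumerate}
\end{theorem}

In particular, the dynamical degrees which occur in a given rank form a closed discrete subset of $\bbR$.

For quivers of surfaces, Theorem~\ref{Thm:Tits} follows from the theorem of Ivanov and McCarthy \cite{Ivanov,McC}, and Theorem~\ref{Thm:Growth} corresponds to the classification of Thurston \cite{Thurston}. The project of extending this theory to cluster modular groups is due to Ishibashi, who defined periodic, reducible and pseudo-Anosov types \cite{Ish1} and proved a fixed point theorem for finite subgroups \cite{Ish2}. The algebraic entropy was studied by Fordy and Hone for quivers of period one \cite{FH}, by Galashin and Pylyavskyy for bipartite recurrent quivers \cite{GP}, and by Ishibashi and Kano for sign-stable automorphisms \cite{IK}. Theorem~\ref{Thm:Growth} makes no assumption on the automorphism. To our knowledge, the Tits alternative was known only for families in which $\Gamma(Q)$ had been computed.

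For birational transformations of surfaces, the corresponding results are due to Cantat \cite{Cantat} and to Diller and Favre \cite{DiF}. In higher dimension the dynamical degree of a birational map can be transcendental \cite{BDJK}; see \cite{Abboud,DaF} for algebraicity results in the affine case.

The proofs rest on an invariant function $I\colon V\times V\to\bbR_{\ge0}$, constructed in Proposition~\ref{Prop:I}, which replaces the intersection number of measured laminations. It is a homogeneous version of the $E$-invariant of \cite{DWZ2,DF}, and it extends the compatibility degree of \cite{FuG}; see also \cite{Cao}. The group $\Gamma$ acts linearly on every cone on which $I$ vanishes, and an unbounded sequence in $\Gamma$ contracts onto such a cone. Proposition~\ref{Prop:Free} turns this into a dichotomy between a free subgroup and an invariant cone. Theorem~\ref{Thm:Tits} follows by an induction, carried out in Proposition~\ref{Prop:Amenable}, which takes the place of cutting a surface into pieces. Theorem~\ref{Thm:Growth} is given by Propositions~\ref{Prop:Exp} and~\ref{Prop:Lin}.

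\section{An intersection function}
In the sequel, $Q$ is Jacobi-finite and $|m|=\sum|m_j|$. The letter $C$ denotes constants which depend only on $Q$ and, from Section~\ref{Sec:Cones} on, on a fixed finite set $\Phi$. Homogeneous means positively homogeneous of degree one.

\begin{proposition}\label{Prop:I}
To each Jacobi-finite quiver one can attach a continuous symmetric function $I\colon V\times V\to\bbR_{\ge0}$ and functions $\psi_y\colon V\to\bbR_{\ge0}$, $y\in\bbZ^N$, with the following properties.
\begin{enumerate}
\item The function $I$ is homogeneous and subadditive in each variable, and $I(m,m')\le C|m||m'|$.
\item If $m_jm_j'<0$, then $I(m,m')\ge|m_jm_j'|$.
\item If $I(z,z')=0$, then $I(z+z',m)=I(z,m)+I(z',m)$ for all $m\in V$.
\item Each $\psi_y$ is the maximum of finitely many integral linear forms, and $\psi_y\ge I(y,\cdot)$.
\item The construction commutes with relabellings and with the mutations \eqref{eq:trop}. In particular $I(gm,gm')=I(m,m')$ and $\psi_{gy}(gm)=\psi_y(m)$ for $g\in\Gamma$.
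\end{enumerate}
\end{proposition}

Let $W$ be an admissible potential, with Jacobian algebra $A$. All $A$-modules will be finite-dimensional. A \emph{presentation} is a morphism $f\colon P^-\to P^+$ of projective modules, viewed as a complex. Its \emph{weight} is $m=[P^+]-[P^-]\in\bbZ^N$, and it is \emph{reduced} if $P^+$ and $P^-$ have no common direct summand. For a module $M$ we put $\langle m,M\rangle=\sum_j m_j\dim M_j$. This equals $\dim\Hom(P^+,M)-\dim\Hom(P^-,M)$, so
\begin{equation}\label{eq:Euler}
\dim\Hom(\coker f,M)\ge\langle m,M\rangle,\qquad
\dim\Hom(M,\ker\nu f)\ge-\langle m,M\rangle,
\end{equation}
where $\nu$ is the Nakayama functor.

For two presentations $f,f'$, the space $\Hom(f,f'[1])$ in the homotopy category is the quotient of $\Hom(P^-,P'^+)$ by the maps of the form $af+f'b$. It is the cokernel of $\Hom(P^+,\coker f')\to\Hom(P^-,\coker f')$. From this and the definition of $\nu$ we get
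\begin{equation}\label{eq:E}
\begin{aligned}
\dim\Hom(f,f'[1])&=\dim\Hom(\coker f,\coker f')-\langle m,\coker f'\rangle,\\
\dim\Hom(f',f[1])&=\dim\Hom(\coker f,\ker\nu f').
\end{aligned}
\end{equation}
Let $E(f,f')$ be the sum of these two numbers, and let $e_W(m,m')$ be the minimum of $E(f,f')$ over presentations of weights $m,m'$. The function $E$ is upper semicontinuous, and a general morphism between two given projective modules is homotopy equivalent to a reduced presentation. So the minimum is attained on a dense open set of pairs of reduced presentations. Taking direct sums, we see that $e_W$ is subadditive in each variable.

We use two known results.

\smallskip
(a) The mutation $\mu_kW$ is admissible, and mutation is an involution up to right equivalence \cite{DWZ1}. There is a mutation of presentations, defined up to homotopy, which preserves $E$ and sends a general reduced presentation of weight $m$ to a presentation of weight $\mu_km$. See \cite[Lemma 5.2, Theorem 7.1]{DWZ2}, \cite[Section 7]{DF} and \cite[Theorem 1.3]{Pla}; we choose between left and right modules so that the rule is \eqref{eq:trop}. Consequently
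\begin{equation}\label{eq:mut}
e_{\mu_kW}(\mu_km,\mu_km')=e_W(m,m').
\end{equation}

(b) Let $M$ be a module, and let $\hom(m,M)$ be the minimum of $\dim\Hom(\coker f,M)$ over presentations of weight $m$. By a theorem of Fei \cite[Theorem 3.6]{Fei},
$$\inf_{t\ge1}\frac{\hom(tm,M)}{t}=F_M(m),\qquad\text{where}\quad F_M(m)=\max_{U\subset M}\langle m,U\rangle$$
and $U$ runs over the submodules of $M$.

\smallskip
An element of $\Gamma$ need not preserve a given potential. The next lemma removes the dependence on $W$.

\begin{lemma}\label{Lem:Generic}
There is an admissible potential $W$ such that $e_W\le e_{W'}$ for every admissible potential $W'$.
\end{lemma}
\begin{proof}
Fix $m,m'\in\bbZ^N$. Choose an admissible $W'$ and presentations $f,f'$ of these weights for which $E(f,f')$ is as small as possible, and write $f,f'$ as matrices over the path algebra. Let $\fm$ be the arrow ideal and $J(W)$ the Jacobian ideal. For some $D$, the inclusion $\fm^D\subset J(W)+\fm^{D+1}$ holds when $W=W'$. This is a Zariski open condition on finitely many coefficients of $W$, and it implies that the Jacobian algebra is $\bbC Q/(J(W)+\fm^D)$. On this open set, $E(f,f')$ is the corank of a matrix whose entries are polynomials in those coefficients. So on a smaller open set, still containing $W'$, the Jacobian algebra is finite-dimensional and $e_W(m,m')\le e_{W'}(m,m')$.

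Potentials are non-degenerate outside countably many hypersurfaces \cite[Corollary 7.4]{DWZ1}. As $\bbC$ is uncountable, some $W$ satisfies all of these countably many conditions.
\end{proof}

We fix such a $W$ and write $e=e_W$. For $m,m',y\in\bbZ^N$ we define
$$I(m,m')=\inf_{s,t\ge1}\frac{e(sm,tm')}{st},\qquad \psi_y(m)=\inf_{t\ge1}\frac{e(y,tm)}{t}.$$
By subadditivity the quotients do not increase when $s$ or $t$ is replaced by a multiple. Hence $I$ is homogeneous and subadditive in each variable, and $\psi_y$ is so in $m$. Clearly $e(m,m')\le C|m||m'|$. Therefore $I$ is locally Lipschitz and $\psi_y$ is $C|y|$-Lipschitz, and they extend by homogeneity and continuity to real $m,m'$. Moreover
\begin{equation}\label{eq:limit}
I(y,m)=\lim_{s\to\infty}\frac{\psi_{s!\,y}(m)}{s!}\qquad(y\in\bbZ^N,\ m\in V).
\end{equation}

The following is a quantitative form of the relation between $E$-invariants and numerical torsion classes studied in \cite{AI}.

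\begin{lemma}\label{Lem:Torsion}
Let $z,z'\in V$ and let $X$ be a module. Suppose that $\langle z,X'\rangle>0$ for every non-zero quotient $X'$ of $X$, and that $\langle z',X\rangle<0$. Then $I(z,z')>0$.
\end{lemma}
\begin{proof}
The quotients $X'$ have finitely many dimension vectors. So there is $c>0$ such that, for $w,w'$ in conical neighbourhoods of $z,z'$,
$$\langle w,X'\rangle\ge c|w|\dim X',\qquad\langle w',X\rangle\le-c|w'|.$$
The first inequality also holds for quotients of direct sums of copies of $X$, since these are filtered by quotients of $X$.

Take $w,w'$ integral, and let $f,f'$ be presentations of these weights. Let $U\subset\ker\nu f'$ be the sum of the images of all morphisms from $X$. By \eqref{eq:Euler},
$$\dim X\cdot\dim U\ge\dim\Hom(X,\ker\nu f')\ge c|w'|.$$
By \eqref{eq:E} and \eqref{eq:Euler},
$$E(f,f')\ge\dim\Hom(\coker f,U)\ge\langle w,U\rangle\ge\frac{c^2|w||w'|}{\dim X}.$$
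The same bound follows for $I(w,w')$, and then for $I(z,z')$ by continuity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:I}]
We have already proved (1). Since $e$ is the minimum of $e_W$ over all admissible potentials, (5) follows from \eqref{eq:mut}.

If $f,f'$ are reduced, they lie in the radical, and so do the maps $af+f'b$. Hence $\dim\Hom(f,f'[1])\ge\sum_j[-m_j]_+[m_j']_+$. This gives (2).

To prove (4), take a very general reduced presentation $f'$ of weight $y$. Then $e(m,y)=\min_fE(f,f')$ for all $m\in\bbZ^N$, where $f$ has weight $m$. By \eqref{eq:E} and (b),
\begin{equation}\label{eq:psi}
\psi_y(m)=F_M(m)-\langle m,\coker f'\rangle,\qquad M=\coker f'\oplus\ker\nu f'.
\end{equation}
This has the required form, and $\psi_y\ge I(y,\cdot)$ by definition.

Finally suppose that $I(z,z')=0$. By \eqref{eq:limit}, \eqref{eq:psi} and continuity, (3) will follow if $F_M(z+z')=F_M(z)+F_M(z')$ for every module $M$. Let $U$ and $U'$ be submodules of $M$ which are minimal among those maximizing $\langle z,\cdot\rangle$ and $\langle z',\cdot\rangle$ respectively. Then $z$ is positive on every non-zero quotient of $U$. Lemma~\ref{Lem:Torsion}, applied to the quotient $(U+U')/U'$ of $U$, gives $\langle z',U+U'\rangle\ge\langle z',U'\rangle$. In the same way $\langle z,U+U'\rangle\ge\langle z,U\rangle$. So $U+U'$ maximizes both forms, which proves the equality.
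\end{proof}

\section{Isotropic cones}\label{Sec:Cones}
\begin{definition}
Two points $z,z'\in V$ are \emph{compatible} if $I(z,z')=0$. A subset $S\subset V$ is \emph{isotropic} if $I$ vanishes on $S\times S$, diagonal included. We write $S^\perp$ for the set of points compatible with all points of $S$.
\end{definition}

By Proposition~\ref{Prop:I}(1), the set $S^\perp$ is a closed convex cone, and the closed convex cone generated by an isotropic set is isotropic. We denote by $F_2$ the free group of rank $2$.

\begin{lemma}\label{Lem:Linear}
Let $g\in\Gamma$, and let $S\subset V$ be isotropic.
\begin{enumerate}
\item If $z,z'$ are compatible, then $|z+z'|=|z|+|z'|$ and $g(z+z')=gz+gz'$.
\item On $S$, the map $g$ coincides with a matrix of $\GL_N(\bbZ)$.
\item Let $H\subset\Gamma$ be a subgroup which preserves $S$ and does not contain $F_2$, and let $H_1$ be the pointwise stabilizer of $S$ in $H$. Then $H/H_1$ is virtually polycyclic, of Hirsch length at most $N^2$.
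\end{enumerate}
\end{lemma}
\begin{proof}
By parts (2) and (5) of Proposition~\ref{Prop:I}, no coordinate takes opposite signs at two compatible points, and this remains true after any sequence of mutations. The map \eqref{eq:trop} is linear on each of the half-spaces $\pm m_k\ge0$. This gives (1) and (2).

Let $L_S$ be the smallest rational subspace containing $S$. Two integral matrices which agree on $S$ agree on $L_S$, and an element of $\GL_N(\bbZ)$ which preserves $S$ preserves $L_S$. So (2) gives an embedding of $H/H_1$ in $\GL(L_S\cap\bbZ^N)$. This quotient does not contain $F_2$, hence it is virtually solvable by Tits' theorem \cite{Tits}, and virtually polycyclic by Mal'cev's theorem \cite[Chapter 2]{Segal}. Its Hirsch length is its virtual cohomological dimension, which is at most $N^2$ because it is discrete in $\GL_N(\bbR)$.
\end{proof}

We now introduce the cones which play the role of subsurfaces. For a finite set $\Phi\subset\bbZ^N$, put
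$$\psi_\Phi=\sum_{y\in\Phi}\psi_y,\qquad Y=Y_\Phi=\{m\in V\mid\psi_\Phi(m)=0\},\qquad R=Y\cap Y^\perp.$$
For instance $Y_\emptyset=V$. By Proposition~\ref{Prop:I}(4), $Y$ is a rational polyhedral convex cone contained in $\Phi^\perp$. The cone $R$ is isotropic, so it contains no line. A subgroup of $\Gamma$ which \emph{fixes} $\Phi$, by which we always mean pointwise, preserves $\psi_\Phi$, $Y$ and $R$.

For $y\in Y$ let $\hat y$ be the restriction of $I(y,\cdot)$ to $Y$. We put
$$\calX=\{\hat y\mid y\in Y\}.$$
This is a cone, not convex in general, in the vector space of continuous homogeneous functions on $Y$. We give this space the norm $\|\xi\|=\sup\{|\xi(y)|\mid y\in Y,\ |y|\le1\}$. The map $y\mapsto\hat y$ is Lipschitz.

\begin{lemma}\label{Lem:Decomp}
The cone $R$ is polyhedral. Every $y\in Y$ can be written $y=y'+r$, where $y'\in Y$, $r\in R$, $\hat y'=\hat y$ and $|y'|\le C\|\hat y\|$.
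\end{lemma}
\begin{proof}
Let $L=R-R$, and let $\pi\colon V\to V/L$ be the projection. By Proposition~\ref{Prop:I}(3), adding an element of $R$ to $y\in Y$ does not change $\hat y$. So $\hat y$ depends only on $\pi(y)$. Since $\hat y=0$ if and only if $y\in R$, we get $R=Y\cap L$, which is polyhedral.

The polyhedron $Y\cap\pi^{-1}(\pi y)$ has recession cone $R$. So $y=y'+r$ with $r\in R$ and $y'$ in the convex hull of its vertices. Each vertex is the image of $\pi y$ under one of finitely many linear maps, whence $|y'|\le C|\pi y|$.

It remains to see that $|\pi y|\le C\|\hat y\|$. If not, there are $y_n\in Y$ with $|\pi y_n|=1$ and $\hat y_n\to0$. Replacing $y_n$ by $y_n'$, we may assume that they converge to some $y$. Then $\hat y=0$ and $\pi y\ne0$, which is impossible.
\end{proof}

It follows that $\calX$ is closed and that its closed bounded subsets are compact. The function $I$ descends to $\calX$ by $I(\hat y,\hat y')=I(y,y')$, and
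\begin{equation}\label{eq:LipI}
|I(\xi,\eta)-I(\xi',\eta)|\le C\|\xi-\xi'\|\,\|\eta\|.
\end{equation}
We use the words compatible and isotropic in $\calX$ as well. Note that $I(\xi,\hat y)=\xi(y)$ is a linear form in $\xi$, and that no non-zero element is compatible with all of $\calX$.

By Proposition~\ref{Prop:I}(3), the map $y\mapsto\hat y$ is additive on isotropic convex cones of $Y$. Hence \emph{an isotropic subset of $\calX$ spans a vector space of dimension at most $N$, and the closed convex cone which it generates is an isotropic subset of $\calX$.}

Let $g\in\Gamma$ fix $\Phi$. It acts linearly on functions by $(g\xi)(y)=\xi(g^{-1}y)$, and it sends $\hat y$ to $\widehat{gy}$. Put
$$\|g\|_Y=\sup\{I(gy,y')\mid y,y'\in Y,\ |y|,|y'|\le1\}.$$
Then $\|g^{-1}\|_Y=\|g\|_Y$. Since $(g\xi)(y)=I(\xi,g^{-1}\hat y)$, the inequality \eqref{eq:LipI} gives
\begin{equation}\label{eq:Lipg}
\|g\xi-g\xi'\|\le C\|g\|_Y\|\xi-\xi'\|\qquad(\xi,\xi'\in\calX).
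\end{equation}
A group $H$ fixing $\Phi$ is \emph{bounded on $\calX$} if $\sup_{g\in H}\|g\|_Y<\infty$.

\begin{lemma}\label{Lem:Bounded}
Let $H\subset\Gamma$ fix $\Phi$ and $R$.
\begin{enumerate}
\item We have $|gy|\le|y|+C\|g\hat y\|$ for all $g\in H$ and $y\in Y$.
\item If $H$ is bounded on $\calX$, there are a subgroup $H'$ of finite index and an $H'$-invariant function $\psi$ on $V$ with the following property. For each $g\in H'$ there is a constant $c(g)$ such that
$$|gm-m|\le c(g)\,\psi(m)\qquad\text{for all }m\in V.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $gy=y'+r$ as in Lemma~\ref{Lem:Decomp}. By Lemma~\ref{Lem:Linear}(1) we have $y=g^{-1}y'+r$ and $|y|=|g^{-1}y'|+|r|$. So $|r|\le|y|$, which proves (1).

Let $y_1,\dots,y_p$ be integral generators of the cone $Y$. If $H$ is bounded on $\calX$, their orbits are bounded by (1), hence finite. Let $H'$ be their common stabilizer, and put $\Phi'=\Phi\cup\{y_1,\dots,y_p\}$ and $\psi=\psi_{\Phi'}$. A point of $Y_{\Phi'}$ lies in $Y$ and is compatible with all $y_i$. So $Y_{\Phi'}\subset R$, and $H'$ fixes $Y_{\Phi'}$. As $\psi$ is a maximum of finitely many linear forms, Hoffman's bound \cite{Hoffman} says that the distance from $m$ to $Y_{\Phi'}$ is at most a constant times $\psi(m)$. Each $g$ is Lipschitz, so (2) follows.
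\end{proof}

\begin{definition}
The \emph{depth} $d(\Phi)\in\{0,\dots,N\}$ is the largest dimension of the span of an isotropic subset of $Y_\Phi^\perp$.
\end{definition}

\begin{lemma}\label{Lem:Depth}
Let $H\subset\Gamma$ be a finitely generated group which fixes $\Phi$ and a point $z\in Y\setminus R$ with $I(z,z)=0$. Then $H$ fixes a finite set $\Phi'\subset\bbZ^N$ with $d(\Phi')>d(\Phi)$.
\end{lemma}
\begin{proof}
The fixed locus of each generator of $H$ is a finite union of rational polyhedral cones, and so is the fixed locus of $H$. Let $\Phi'$ be the union of $\Phi$ and of a finite set of integral generators of one of these cones containing $z$. Then $Y_{\Phi'}\subset Y\cap z^\perp$.

Let $S\subset Y^\perp$ be isotropic and span a space of dimension $d(\Phi)$. Since $z\in Y$, the set $S\cup\{z\}$ is isotropic, and it lies in $Y_{\Phi'}^\perp$. Since $z\notin R$, there is $m\in Y$ with $I(z,m)>0$. By Proposition~\ref{Prop:I}(3), the function $I(\cdot,m)$ agrees on $S\cup\{z\}$ with a linear form. This form vanishes on $S$ and not at $z$, so $z$ is not in the span of $S$.
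\end{proof}

\section{Construction of free subgroups}
In this section $H\subset\Gamma$ is a subgroup which fixes $\Phi$. We study the limits of its elements after rescaling. For linear groups this method goes back to Furstenberg, and was used to produce proximal elements and free subgroups in \cite{AMS,BG}. We first need a substitute for Zariski density.

\begin{lemma}\label{Lem:Four}
Let $\xi\in\calX$ satisfy $I(\xi,\xi)=0$. Then either the orbit of $\xi$ under some subgroup of finite index of $H$ is isotropic, or there are $g_1,\dots,g_4\in H$ such that $I(g_a\xi,g_b\xi)>0$ for all $a\ne b$.
\end{lemma}
\begin{proof}
Let $\mathcal{E}$ be the vector space of functions spanned by the orbit $H\xi$. Suppose that it has infinite dimension, and choose an infinite linearly independent subset of the orbit. It does not contain $N+1$ pairwise compatible elements, because these would form an isotropic set. By Ramsey's theorem it contains four pairwise incompatible elements.

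Suppose now that $\mathcal{E}$ has finite dimension. Let $H^0$ be a subgroup of finite index whose image in $\GL(\mathcal{E})$ has irreducible Zariski closure. The function $p(g)=I(g\xi,\xi)$ is a matrix coefficient of $\mathcal{E}$, and $I(g_a\xi,g_b\xi)=p(g_b^{-1}g_a)$. If $p$ vanishes on $H^0$, then $H^0\xi$ is isotropic. Otherwise we choose $g_1,\dots,g_4\in H^0$ one after the other, avoiding at each step finitely many proper Zariski closed subsets.
\end{proof}

\begin{proposition}\label{Prop:Free}
Suppose that $H$ is not bounded on $\calX$. Then either $H$ contains $F_2$, or there is a non-zero $\xi\in\calX$ whose orbit under some subgroup of finite index of $H$ is isotropic.
\end{proposition}
\begin{proof}
We assume that there is no such $\xi$. Then the second case of Lemma~\ref{Lem:Four} holds for every non-zero $\xi$ with $I(\xi,\xi)=0$.

\smallskip
\emph{Step 1: limit maps.} Let $\calL$ be the set of non-zero maps $h\colon\calX\to\calX$ which are limits, uniformly on bounded sets, of sequences $g_n/t_n$ with $g_n\in H$ and $t_n\to\infty$. For such a sequence $\|g_n\|_Y/t_n$ is bounded, so the maps $g_n^{\pm1}/t_n$ are uniformly Lipschitz by \eqref{eq:Lipg}. Taking $t_n=\|g_n\|_Y$, the Arzel\`a--Ascoli theorem shows that $\calL$ is not empty. It also shows that a subsequence of $g_n^{-1}/t_n$ converges to a map $h^*$. We have
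$$I(h\xi,\eta)=I(\xi,h^*\eta).$$
This identity determines $h^*$, and shows that $h^*\in\calL$. If $h,h'\in\calL$ and $g\in H$, then $h'gh$ is zero or belongs to $\calL$, and $(h'gh)^*=h^*g^{-1}h'^*$.

The image of $h\in\calL$ is isotropic, because
$$I(h\xi,h\eta)=\lim_{n\to\infty}\frac{I(\xi,\eta)}{t_n^2}=0.$$
Let $Z(h)\subset\calX$ be the closed convex cone which it generates. We call the dimension of $Z(h)$ the \emph{rank} of $h$. Since $H$ acts linearly on functions, the restriction of $h$ to any convex cone contained in $\calX$ extends to a linear map on the span of that cone.

\smallskip
\emph{Step 2: minimal rank.} Choose $h\in\calL$ of minimal rank, and put $Z=Z(h)$. We claim that, for $h'\in\calL$ and $g\in H$,
\begin{equation}\label{eq:dich}
\text{$h'$ vanishes either on all of $gZ$ or at no non-zero point of $gZ$.}
\end{equation}
Indeed, if $h'$ is not zero on $gZ$, then $h'gh\in\calL$. Its rank is the rank of the linear extension of $h'$ to the span of $gZ$. By minimality this linear map is injective.

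Take $\eta$ with $h^*\eta\ne0$. By Lemma~\ref{Lem:Four} there is $g\in H$ with $I(gh^*\eta,h^*\eta)>0$. Then $k=hgh^*$ satisfies $I(k\eta,\eta)>0$, so $k\in\calL$. Both $k$ and $k^*=hg^{-1}h^*$ have their image in $Z$, and by minimality each image spans the same space as $Z$. Now $k\xi=0$ if and only if $\xi$ is compatible with the image of $k^*$, and similarly with $k$ and $k^*$ exchanged. As $I(\xi,\cdot)$ is linear on $Z$, we obtain
\begin{equation}\label{eq:ker}
k\xi=0\iff k^*\xi=0\iff\xi\text{ is compatible with all of }Z.
\end{equation}

\smallskip
\emph{Step 3: ping-pong.} Apply Lemma~\ref{Lem:Four} to a non-zero element of $Z$, and put $Z_a=g_aZ$ for $a=1,\dots,4$. For $a\ne b$, the cone $g_a^{-1}Z_b$ is not compatible with $Z$. By \eqref{eq:dich} and \eqref{eq:ker}, the maps $kg_a^{-1}$ and $k^*g_a^{-1}$ vanish at no non-zero point of $Z_b$. They vanish on $Z_a$, so $Z_a\cap Z_b=\{0\}$.

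The unit sphere $\Sigma$ of $\calX$ is compact, and $H$ acts on it by $\xi\mapsto g\xi/\|g\xi\|$. Choose disjoint compact neighbourhoods $U_b\subset\Sigma$ of the sets $Z_b\cap\Sigma$, so small that $kg_a^{-1}$ and $k^*g_a^{-1}$ do not vanish on $U_b$ for $a\ne b$. Let $\gamma_n\in H$ and $t_n$ be such that $\gamma_n/t_n\to k$ and $\gamma_n^{-1}/t_n\to k^*$, and put
$$\alpha=g_1\gamma_ng_2^{-1},\qquad\beta=g_3\gamma_ng_4^{-1}.$$
As $n\to\infty$, the maps $\alpha/t_n$ converge uniformly on $\Sigma$ to $g_1kg_2^{-1}$. This limit has its image in $Z_1$ and does not vanish on $U_1\cup U_3\cup U_4$. The same reasoning applies to $\alpha^{-1}$ and $\beta^{\pm1}$. So for large $n$,
\begin{align*}
\alpha(U_1\cup U_3\cup U_4)&\subset U_1,&\alpha^{-1}(U_2\cup U_3\cup U_4)&\subset U_2,\\
\beta(U_1\cup U_2\cup U_3)&\subset U_3,&\beta^{-1}(U_1\cup U_2\cup U_4)&\subset U_4.
\end{align*}
By the ping-pong lemma, $\alpha$ and $\beta$ generate a free group of rank $2$.
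\end{proof}

\section{Groups without free subgroups}
The class of elementary amenable groups contains the virtually polycyclic groups, and is closed under extensions and directed unions. The Hirsch length of such groups is additive in extensions, is unchanged on passing to a subgroup of finite index, and is the supremum of its values on finitely generated subgroups; see \cite{HL}.

\begin{proposition}\label{Prop:Amenable}
Let $H\subset\Gamma$ be a subgroup which fixes $\Phi$ and does not contain $F_2$. Then $H$ is elementary amenable, of Hirsch length at most $(N+2-d(\Phi))N^2$.
\end{proposition}
\begin{proof}
We use descending induction on $d(\Phi)\le N$.

Suppose first that $H$ is bounded on $\calX$. Let $H_1$ be the subgroup which fixes $R$. By Lemma~\ref{Lem:Linear}(3), the quotient $H/H_1$ is virtually polycyclic, of Hirsch length at most $N^2$. Let $H'\subset H_1$ and $\psi$ be given by Lemma~\ref{Lem:Bounded}(2), and consider a subgroup of $H'$ with a finite symmetric set of generators. Since $\psi$ is invariant, there is a constant $c$ such that a word of length $n$ in these generators moves each of $-e_1,\dots,-e_N$ by at most $cn$. An element of $\Gamma$ is determined by the images of these $N$ lattice points. So words of length at most $n$ represent $O(n^{N^2})$ elements. By Gromov's theorem \cite{Gromov} the subgroup is virtually nilpotent, and its Hirsch length is at most its degree of growth, hence at most $N^2$. Thus $H$ is elementary amenable, of Hirsch length at most $2N^2$.

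Suppose now that $H$ is not bounded on $\calX$. By Proposition~\ref{Prop:Free}, there are a subgroup $H^0$ of finite index and a point $z\in Y\setminus R$ such that $H^0z$ is isotropic. Let $H_1\subset H^0$ be the subgroup which fixes this orbit. Again $H^0/H_1$ is virtually polycyclic, of Hirsch length at most $N^2$. By Lemma~\ref{Lem:Depth}, each finitely generated subgroup of $H_1$ fixes a set of depth greater than $d(\Phi)$. In particular this case does not occur when $d(\Phi)=N$. By induction, $H_1$ is elementary amenable, of Hirsch length at most $(N+1-d(\Phi))N^2$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Tits}]
Suppose that $H$ does not contain $F_2$. Passing to a subgroup of finite index, we may assume that $H\subset\Gamma$. By Proposition~\ref{Prop:Amenable} with $\Phi=\emptyset$, the group $H$ is elementary amenable, of Hirsch length at most $(N+2)N^2$. By the theorem of Hillman and Linnell \cite{HL}, an elementary amenable group of finite Hirsch length has a locally finite normal subgroup $T$ with virtually solvable quotient.

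The finite groups of birational transformations of $\bbP^N_\bbQ$ have bounded order, by Prokhorov and Shramov \cite[Theorem 1.4]{PS} together with Birkar \cite{Birkar}. Hence $T$ is finite. The centralizer of $T$ has finite index in $H$, and it is a central extension of a virtually solvable group. So $H$ is virtually solvable.
\end{proof}

\section{Growth of degrees}
For $g\in\Gamma$ let $\|g\|=\sup_{|m|\le1}|gm|$, and let $\Lip(g)$ be the Lipschitz constant of $g$ on $V$.

\begin{lemma}\label{Lem:Norms}
The ratios of the four numbers $\|g\|$, $\|g^{-1}\|$, $\Lip(g)$ and $\deg g$ are bounded independently of $g\in\Gamma$.
\end{lemma}
\begin{proof}
By parts (1) and (2) of Proposition~\ref{Prop:I},
$$|m|\le\sum_j\big(I(m,e_j)+I(m,-e_j)\big)\le C|m|.$$
So $\|g\|$ is comparable to $\|g\|_V=\|g^{-1}\|_V$, and hence to $\|g^{-1}\|$. Clearly $\|g\|\le\Lip(g)$. Each coordinate of $gm$ is the difference of the support functions of the Newton polytopes of two polynomials of degree at most $\deg g$. Thus $\Lip(g)\le C\deg g$.

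Finally, by the separation formula \cite[Proposition 3.13]{FZ}, the birational map $g$ is given by
$$u_j\mapsto u^{c_j}\prod_iF_i(u)^{b_{ij}},$$
where the $c_j$ are the $c$-vectors and the $F_i$ are the $F$-polynomials of the final seed. The entries of $c_j$ are at most $\|g\|$ in absolute value. By \cite{DWZ2}, the $g$-vectors of the final seed are the points $g^{-1}e_i$, and $F_i$ is the $F$-polynomial of a submodule of a sum of at most $|g^{-1}e_i|$ indecomposable injective modules. So $\deg F_i\le C\|g^{-1}\|$, and $\deg g\le C\|g\|$.
\end{proof}

In particular $\lambda(\varphi)=\lim\|\varphi^n\|^{1/n}=\lambda(\varphi^{-1})$. We will use the following consequence of Brouwer's theorem: a linear automorphism which preserves a non-zero closed convex cone containing no line has an eigenvector in that cone, with positive eigenvalue.

\begin{proposition}\label{Prop:Exp}
If $\lambda=\lambda(\varphi)>1$, then case $(3)$ of Theorem~$\ref{Thm:Growth}$ holds.
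\end{proposition}
\begin{proof}
Put $a_n=\|\varphi^n\|$, and choose numbers $1<\lambda_j<\lambda$ converging to $\lambda$. Since $a_n\lambda_j^{-n}\to\infty$, there is $n_j\ge j$ such that $a_n\lambda_j^{-n}\le a_{n_j}\lambda_j^{-n_j}$ for all $0\le n\le n_j$. Choose $m_j$ with $|m_j|=1$ and $|\varphi^{n_j}m_j|=a_{n_j}$. After passing to a subsequence, $\varphi^{n_j}m_j/a_{n_j}$ converges to a point $z_0\ne0$. By the choice of $n_j$,
$$|\varphi^{-t}z_0|\le\lambda^{-t}\qquad(t\ge0).$$
For $s,t\in\bbZ$ we have
$$I(\varphi^sz_0,\varphi^tz_0)=\lim_{j\to\infty}\frac{I(\varphi^sm_j,\varphi^tm_j)}{a_{n_j}^2}=0.$$
So the closed convex cone $Z$ generated by the orbit of $z_0$ is isotropic. By Lemma~\ref{Lem:Linear} it contains no line, and $\varphi$ acts on it linearly. Let $z\in Z$ be an eigenvector, with eigenvalue $\mu>0$. It is a linear combination of finitely many points of the orbit, so $|\varphi^{-t}z|=O(\lambda^{-t})$ and $\mu\ge\lambda$. On the other hand $\mu^n\le a_n$ for all $n$. Hence $\mu=\lambda$.

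The point $z$ lies in the relative interior of a rational polyhedral cone on which $\varphi$ is given by a matrix $G\in\GL_N(\bbZ)$. Let $L_z$ be the smallest rational subspace containing $z$. It lies in the span of this cone, and $GL_z=L_z$. So $\lambda$ is an algebraic unit of degree at most $N$, and its conjugates are eigenvalues of $G$ on $L_z$. For each $n\in\bbZ$, the maps $\varphi^n$ and $G^n$ agree near $z$ in $L_z$. The norm of $G^n$ on $L_z$ is therefore at most $\Lip(\varphi^n)$. By Lemma~\ref{Lem:Norms}, the spectral radii of $G$ and $G^{-1}$ on $L_z$ are at most $\lambda$.
\end{proof}

The lower bound in case (2) comes from a general property of piecewise linear maps.

\begin{lemma}\label{Lem:Lower}
Let $f\colon V\to V$ be continuous, and given by an integral matrix on each cone of a complete rational fan. Suppose that, for some constant $c$, there are arbitrarily long segments of orbits of $f$ in $\bbZ^N$ which consist of distinct points and have steps of length at most $c$. Then $\limsup\Lip(f^n)/n>0$.
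\end{lemma}
\begin{proof}
Let $L$ be a rational subspace such that $f(m+l)=f(m)+l$ for all $m\in V$ and $l\in L$; we can start with $L=0$. We use descending induction on $\dim L$. If $L=V$, then $f$ is the identity and the hypothesis fails. Let $m_t$ be the initial point of a segment of length $t$. We are free to translate the segments by $L\cap\bbZ^N$.

Suppose that $m_t$ is bounded modulo $L$. Passing to a subsequence and translating, we may assume that $m_t$ is constant. Its forward orbit is then infinite, with steps of length at most $c$. If this orbit is bounded modulo $L$, it contains a point $m$ with $f^p(m)=m+l$, where $p\ge1$ and $0\ne l\in L$. Then $f^{pn}(m)=m+nl$, and the lemma follows. If not, we take our segments along this orbit.

We may therefore assume that $m_t\to\infty$ modulo $L$ and, after translating and passing to a subsequence, that $m_t/|m_t|\to z\notin L$. Since the steps are bounded, $f(z)=z$. Define $f'$ by
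$$f(z+v)=z+f'(v)\qquad\text{for small }v,$$
and extend it by homogeneity. It is again integral and piecewise linear. It commutes with the translations by $L$. It also commutes with those by the smallest rational subspace containing $z$, on which $f$ is the identity near $z$. Moreover $f'=f$ on a conical neighbourhood of $z$. For any fixed $n$, the first $n$ points of the segment starting at $m_t$ lie in this neighbourhood when $t$ is large. So $f'$ satisfies the hypothesis, with a larger subspace $L$. Since $f'^n=f^n$ near $z$, and $f'^n$ commutes with translation by $z$, we have $\Lip(f'^n)\le\Lip(f^n)$. We conclude by induction.
\end{proof}

\begin{proposition}\label{Prop:Lin}
If $\varphi$ has infinite order and $\lambda(\varphi)=1$, then case $(2)$ of Theorem~$\ref{Thm:Growth}$ holds.
\end{proposition}
\begin{proof}
Among the finite subsets of $\bbZ^N$ fixed by some positive power of $\varphi$, choose $\Phi$ of maximal depth, and let $g$ be such a power. We will replace $g$ by a further power several times. Since $\|g^{\pm n}\|$ grows subexponentially, $g$ fixes every ray of $V$ which it preserves. By \eqref{eq:Lipg} the same is true in $\calX$. The cone $R$ is polyhedral and contains no line, and $g$ acts linearly on it. So we may assume that $g$ fixes $R$.

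We claim that $\langle g\rangle$ is bounded on $\calX$. Suppose that it is not. By Proposition~\ref{Prop:Free}, we may assume that $g$ has a non-zero isotropic orbit in $\calX$. The closed convex cone generated by this orbit is finite-dimensional and consists of non-negative functions. So it contains an eigenvector $\xi=\hat y\ne0$, and $g\xi=\xi$. The orbit of $y$ is isotropic, and it is bounded by Lemma~\ref{Lem:Bounded}(1). On the closed convex cone which it generates, $g$ is linear and $m\mapsto\hat m$ is additive. Hence a limit point $z$ of the averages $\frac1n\sum_{j<n}g^jy$ satisfies $gz=z$ and $\hat z=\xi$. Lemma~\ref{Lem:Depth} now contradicts the choice of $\Phi$.

By Lemma~\ref{Lem:Bounded}(2), we may assume that $|gm-m|\le c\,\psi(m)$ for some constant $c$ and some $g$-invariant function $\psi=\psi_{\Phi'}$. This function is bounded on the unit ball, so $\|g^n\|=O(n)$. Since $g$ has infinite order, one of the points $-e_j$ has an infinite orbit, and its steps are bounded. By Lemmas~\ref{Lem:Lower} and~\ref{Lem:Norms}, $\limsup\|g^n\|/n>0$.

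To get a lower bound for all $n$, note that the proof of Lemma~\ref{Lem:Lower} gives more: it produces $p\ge1$ and $c'>0$ such that $\Lip(g^{pn})\ge c'n$ for all large $n$. Since $\|\cdot\|$ is submultiplicative, both bounds pass from a fixed power of $\varphi$ to $\varphi$ itself. Lemma~\ref{Lem:Norms} translates them into bounds for $\deg\varphi^n$.
\end{proof}

The three cases of Theorem~\ref{Thm:Growth} exclude each other, so Propositions~\ref{Prop:Exp} and~\ref{Prop:Lin} complete its proof.

\begin{example}
Let $N=2$ and $b_{21}=a\ge1$, and let $\varphi$ be the mutation at $1$ followed by the exchange of the two vertices. Then
$$\varphi(m_1,m_2)=(m_2+a[m_1]_+,\,-m_1).$$
It has order $5$ if $a=1$, and it falls in case (2) if $a=2$. If $a\ge3$ it falls in case (3), with $\lambda=\frac12(a+\sqrt{a^2-4})$ and $z=(\lambda,-1)$.
\end{example}

\begin{remark}
Some hypothesis on $Q$ is necessary in Theorem~\ref{Thm:Growth}: the degrees attached to the Somos-$4$ recurrence grow polynomially, but faster than linearly \cite{FH}. We do not know whether Theorem~\ref{Thm:Tits} holds for all quivers, or whether the solvable groups occurring in it are virtually abelian, as they are in mapping class groups.
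\end{remark}

\end{document}
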